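\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\e{\varepsilon}
\newcommand\Hess{\operatorname{Hess}}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}
\newcommand\SUCP{{\bf SUCP}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\begin{document}

\title[Unique continuation for Baouendi--Grushin operators]
{Carleman estimates and unique continuation for Baouendi--Grushin
operators with critical potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove strong unique continuation for $\Delta_x+|x|^{2\alpha}\Delta_y$
at the points where the operator degenerates. For rational $\alpha$, in
particular for the classical Grushin operator, the potential need only
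belong to the scale invariant space $L^{Q/2}$, where $Q$ is the
homogeneous dimension. For arbitrary $\alpha>0$ every exponent above $Q/2$
is admissible. In both cases there may also be a gradient potential in
$L^q$, $q>Q$. Neither threshold can be lowered.
\end{abstract}

\maketitle

\section{Introduction}

Unique continuation for degenerate elliptic operators is modeled on the
theory for the Laplacian, which we recall first. Consider a solution of
\[
\Delta u=Vu+W\cdot\nabla u
\]
in $\R^n$ which vanishes of infinite order at a point. The use of weighted
inequalities to show that $u=0$ originates with Carleman \cite{Ca}. For
$W=0$ and $n\ge3$ the optimal Lebesgue condition, $V\in L^{n/2}$, was
reached by Jerison and Kenig \cite{JK}. A second proof, based on bounds for
spherical harmonics, is due to Jerison \cite{Je}. Rough gradient potentials
require a weight adapted to the solution, an idea of Wolff \cite{Wo}. With
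its help Koch and Tataru \cite{KT1} treated $V\in L^{n/2}$ together with
$W$ in a space slightly smaller than $L^n$. For the heat equation the
spherical Laplacian is replaced by the Hermite operator. The corresponding
results are those of Escauriaza \cite{E}, Escauriaza and Vega \cite{EV},
and Koch and Tataru \cite{KT2}.

Here we use the parabolic method of \cite{KT2} to study a stationary
problem. Let $m,k\ge1$, $n=m+k$ and $\alpha>0$. The Baouendi--Grushin
operator and its gradient are
\[
P=\Delta_x+|x|^{2\alpha}\Delta_y,\qquad
Xu=(\nabla_xu,|x|^\alpha\nabla_yu),\qquad z=(x,y)\in\R^m\times\R^k,
\]
and the equation is
\begin{equation}\label{eq}
Pu=Vu+W\cdot Xu .
\end{equation}
All functions may be complex valued. We write $u\in H^1_X$ if
$u,Xu\in L^2$, and by a solution we mean a weak solution which is locally
in $H^1_X$. We set
\[
\kappa=1+\alpha,\qquad s=\frac{|x|^\kappa}{\kappa},\qquad
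R=(s^2+|y|^2)^{\frac12},\qquad B_r=\{R<r\}.
\]
Both $P$ and $R$ are homogeneous under the dilations
$D_r(x,y)=(r^{1/\kappa}x,ry)$, and $R^{1/\kappa}$ is a multiple of the
usual gauge. The homogeneous dimension and the Sobolev exponents are
\[
Q=m+\kappa k,\qquad p=\frac{2Q}{Q-2},\qquad p'=\frac{2Q}{Q+2}.
\]
Rescaling \eqref{eq} preserves $\|V\|_{L^{Q/2}}$ and $\|W\|_{L^Q}$.

Away from $x=0$ the operator is elliptic with smooth coefficients, and
since $Q>n$ such potentials are covered by the elliptic theory. Thus the
problem is located on $\{x=0\}$, and after a translation in $y$ at the
origin. We say that $u$ vanishes there of infinite order if
$\|u\|_{L^2(B_r)}=O(r^N)$ for every $N$. The property to be proved is
\[
\parbox[c]{4in}{\it Every solution of \eqref{eq} in $B_1$ which vanishes of
infinite order at the origin is zero in a neighborhood of the origin.}
\hspace{.4in}\SUCP
\]

The first result of this kind was obtained by Garofalo \cite{Ga} with a
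frequency function. It was extended to variable coefficients by Garofalo
and Vassilev \cite{GV}, and $L^2$ Carleman estimates were given by
Banerjee, Garofalo and Manna \cite{BGM}. In these works the potentials
obey pointwise bounds which force them to vanish on $\{x=0\}$. Only
recently did Banerjee and Garofalo \cite{BG} reach, by $L^2$ methods, a
class which contains all bounded $V$. They also allow variable
coefficients.

The study of $L^r$ potentials began with Garofalo and Shen \cite{GS}. For
$\alpha=k=1$, $m\ge2$ and $W=0$ they adapted Jerison's argument and proved
\SUCP\ for $r>m=Q-2$ if $m$ is even, and for $r>2m^2/(m+1)$ if $m$ is odd.
De Bie and Lian \cite{DL} carried this approach over to integer $\alpha$
and several $y$ variables. As far as we know, the analogue of the
Jerison--Kenig theorem, that is \SUCP\ for $V\in L^{Q/2}$, has remained
open for every choice of $m$, $k$ and $\alpha>0$. Nor do we know of a
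result for general $W$ in a space $L^q$ with $q<\infty$.

Our hypothesis on the gradient potential is
\begin{equation}\label{W}
R^{-\e}W\in L^Q(B_1)\quad\text{for some }\e>0 .
\end{equation}
By H\"older's inequality it holds if $W\in L^q(B_1)$ with $q>Q$. The main
results are the following.

\begin{theorem}\label{t1}
Suppose that $\alpha$ is rational, or that $m=1$. Let $V\in L^{Q/2}(B_1)$
and let $W$ satisfy \eqref{W}. Then \SUCP\ holds.
\end{theorem}

\begin{theorem}\label{t2}
Let $\alpha>0$ be arbitrary. Suppose that $R^{-\e}V\in L^{Q/2}(B_1)$ for
some $\e>0$, which is the case if $V\in L^r(B_1)$ with $r>Q/2$. Let $W$
satisfy \eqref{W}. Then \SUCP\ holds.
\end{theorem}

The conclusion fails for $V\in L^r$, $r<Q/2$, and for $W\in L^q$, $q<Q$;
see the appendix. On functions which are invariant under the circle
action, the sublaplacian of the Heisenberg group $\mathbb H^N$ reduces to
$P$ with $\alpha=k=1$ and $m=2N$. For such solutions Theorem \ref{t1} gives
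strong unique continuation from points of the center with $V\in L^{N+1}$.

The two theorems rest on a scale invariant Carleman inequality. Its
exceptional exponents form the set
\[
\Sigma=\Big\{\frac{Q-2}{2\kappa}+\frac\ell\kappa+j:\ \ell,j=0,1,2,\dots\Big\}.
\]
Here and below $\ell$ is restricted to $\{0,1\}$ if $m=1$. We put
$\eta(\tau)=\min\{1,\operatorname{dist}(\tau,\Sigma)\}$.

\begin{theorem}\label{carleman}
There is $C=C(m,k,\alpha)$ such that
\begin{equation}\label{car}
\|R^{-\tau}u\|_{L^p}\le\frac{C}{\eta(\tau)}\,\|R^{-\tau}Pu\|_{L^{p'}}
\end{equation}
whenever $\tau>0$, $\tau\notin\Sigma$, and $u\in H^1_X$ has compact
support in $\R^n\setminus\{0\}$ and satisfies $Pu\in L^{p'}$.
\end{theorem}

This suffices for Theorem \ref{t1} when $W=0$. In general it only improves
vanishing of infinite order to exponential vanishing. The remaining step
holds for all $\alpha$, with both potentials in the critical spaces.

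\begin{theorem}\label{t4}
Let $u$ solve \eqref{eq} in $B_1$ with $V\in L^{Q/2}$ and $W\in L^Q$. If
$\|u\|_{L^2(B_r)}=O(\exp(-r^{-\e_0}))$ for some $\e_0>0$, then $u=0$ near
the origin.
\end{theorem}

The arithmetic condition in Theorem \ref{t1} comes from $\Sigma$. If
$m\ge2$ and $\alpha$ is irrational then the gaps of $\Sigma$ shrink to
zero. We show in the appendix that the best constant in \eqref{car} can
then tend to infinity with $\tau$. In this case we do not know whether
\SUCP\ holds at the endpoint $V\in L^{Q/2}$.

The proofs follow the scheme of \cite{KT2}:
\begin{enumerate}
\item We introduce an artificial time. The heat operator
$|x|^{2\alpha}\partial_t+P$ leads in self-similar variables to an operator
$H$ of Hermite type. As in \cite{E,EV,KT2}, resolvent bounds for $H$ give
a Carleman estimate with Gaussian weights. Superposing the Gaussians gives
\eqref{car}.
\item As in \cite{KT2}, the resolvent bounds come from the Schr\"odinger
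group of $H$. We estimate the group between dyadic shells in $s$, where
the degeneracy produces a gain. No pointwise bounds for Grushin harmonics
are needed.
\item For Theorem \ref{t4} we use the central construction of \cite{KT2}.
The weight receives extra convexity in a second variable, spread summably
over the dyadic scales of that variable. Here the variable is $s$, and the
convexity localizes the problem to regions where $P$ is elliptic.
\item In these regions we freeze coefficients and apply Wolff's lemma.
The layer within one wavelength of $\{x=0\}$ is treated by a Liouville
theorem.
\end{enumerate}

Lebesgue norms refer to $dz$ unless another measure is indicated. Implicit
constants never depend on $\tau$.

\section{Proof of Theorems \ref{t1} and \ref{t2}}

In this section Theorems \ref{carleman} and \ref{t4} are taken for granted.
A compactly supported $v\in H^1_X$ is a limit of test functions, because
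mollification in $y$ commutes with $X$ and produces a function in $H^1$.
It satisfies the Sobolev inequality (see \cite{FGW,Mo})
\begin{equation}\label{sob}
\|v\|_{L^p}\lesssim\|Xv\|_{L^2}.
\end{equation}
Testing \eqref{eq} with $\psi^2\bar u$, and using H\"older's inequality
and \eqref{sob}, we obtain the energy estimates.

\begin{lemma}\label{energy}
Let $u$ solve \eqref{eq}, and let $\psi$ be a real Lipschitz function with
compact support $K$. Put
$\theta=\|V\|_{L^{Q/2}(K)}^{1/2}+\|W\|_{L^Q(K)}$. Then
\begin{equation}\label{en1}
\|\psi Xu\|_{L^2}\lesssim\|uX\psi\|_{L^2}+\theta\|\psi u\|_{L^p}.
\end{equation}
If $\theta$ is sufficiently small, then
\begin{equation}\label{en2}
\|\psi Xu\|_{L^2}+\|\psi u\|_{L^p}\lesssim\|uX\psi\|_{L^2}.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Theorems \ref{t1} and \ref{t2}]
We choose $\e\in(0,1)$ so that the hypotheses hold with $2\e$ in place of
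$\e$. Since $|XR|=|x|^\alpha\lesssim R^{1-1/\kappa}$ and
$|B_r|=cr^{Q/\kappa}$, the function $R^{\e-1}|XR|$ belongs to $L^Q(B_1)$.
Let $v$ be admissible in Theorem \ref{carleman} and supported in $B_r$,
$r<1$. Testing $Pv$ with $R^{2\e-2\tau}\bar v$ gives, for $\tau\ge1$,
\[
\|R^{\e-\tau}Xv\|_{L^2}\lesssim
\tau\|R^{-\tau}v\|_{L^p}+\|R^{-\tau}Pv\|_{L^{p'}} .
\]
Together with \eqref{car} this shows that
\begin{equation}\label{absorb}
\|R^{-\tau}(Vv+W\cdot Xv)\|_{L^{p'}}\lesssim
\frac{\|V\|_{L^{Q/2}(B_r)}+\tau r^\e}{\eta(\tau)}\,
\|R^{-\tau}Pv\|_{L^{p'}} .
\end{equation}

We select $\tau\in[r^{-\e/3},r^{-\e/3}+1]$. Under the hypotheses of
Theorem \ref{t1} a unit interval contains a bounded number of points of
$\Sigma$, so we can arrange that $\eta(\tau)\gtrsim1$. In general our
interval contains $O(\tau)$ such points, and we can arrange that
$\eta(\tau)\gtrsim\tau^{-1}$. In Theorem \ref{t2} we also have
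$\|V\|_{L^{Q/2}(B_r)}\lesssim r^\e$. In both cases the fraction in
\eqref{absorb} tends to zero with $r$.

Let $\psi_r=\psi(R/r)$, where $\psi$ is smooth, equals $1$ on $[0,\frac12]$
and vanishes on $[1,\infty)$. For $r'\ll r$ the function
$v=(\psi_r-\psi_{r'})u$ satisfies
\[
Pv=Vv+W\cdot Xv+F_r-F_{r'},\qquad
F_r=2X\psi_r\cdot Xu+uP\psi_r-uW\cdot X\psi_r .
\]
The function $F_r$ is supported in $\{r/2\le R\le r\}$. The norms
$\|X\psi_r\|_{L^Q}$ and $\|P\psi_r\|_{L^{Q/2}}$ do not depend on $r$.
Hence, by \eqref{en2},
\[
\|F_r\|_{L^{p'}}\lesssim\|Xu\|_{L^2(B_r)}+\|u\|_{L^p(B_r)}=O(r^N)
\quad\text{for all }N .
\]
For small $r$ we absorb the potentials by \eqref{absorb}, apply
\eqref{car}, and let $r'\to0$. The result is
\[
\|R^{-\tau}u\|_{L^p(B_{r/2})}\lesssim\tau(r/2)^{-\tau},
\qquad\text{hence}\qquad\|u\|_{L^p(B_{r/4})}\lesssim\tau2^{-\tau}.
\]
Since $\tau\approx r^{-\e/3}$, Theorem \ref{t4} applies with $\e_0=\e/4$.
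\end{proof}

\section{The conformal metric and the Hermite operator}\label{sherm}

Write $\omega=x/|x|$. On $\{x\ne0\}$ we introduce the metric, the measure
and the operator
\begin{gather}
g=|x|^{2\alpha}dx^2+dy^2=ds^2+\kappa^2s^2d\omega^2+dy^2,\label{metric}\\
d\mu=|x|^{2\alpha}dz,\qquad L=|x|^{-2\alpha}P.\notag
\end{gather}
Thus $g$ is the product of a metric cone with $\R^k$, and $L$ is the
Laplacian associated with $g$ and $\mu$. If $h_\ell(x)$ is a homogeneous
harmonic polynomial of degree $\ell$, then
\begin{equation}\label{radial}
|x|^{-2\alpha}\Delta_x\big(h_\ell F(s)\big)
=h_\ell\Big(F''+\frac{2\nu_\ell+1}{s}F'\Big),\qquad
\nu_\ell=\frac{2\ell+m-2}{2\kappa}>-\frac12 .
\end{equation}
The $g$-gradient of $R^2/2$ is the generator
$Z=\kappa^{-1}x\cdot\nabla_x+y\cdot\nabla_y$ of the dilations. Moreover
\[
L(R^2/2)=d,\qquad\mu(D_rE)=r^d\mu(E),\qquad
d=2\nu_0+2+k=2+\frac{Q-2}{\kappa}.
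\]

Our Hermite operator is
\[
H=-L+R^2=H_x+H_y,\qquad H_x=-|x|^{-2\alpha}\Delta_x+s^2,\quad
H_y=-\Delta_y+|y|^2 .
\]
The operator $H_x$ belongs to the family studied by Ben Sa\"{\i}d,
Kobayashi and {\O}rsted \cite{BKO}. By \eqref{radial}, the Laguerre
functions $h_\ell L_i^{\nu_\ell}(s^2)e^{-s^2/2}$ are eigenfunctions of
$H_x$ with eigenvalues $4i+2\nu_\ell+2$. We have
$|x|^{2\alpha}dx=c\,s^{2\nu_0+1}ds\,d\omega$, so their products with the
Hermite functions of $y$ provide an orthonormal basis $\{\Psi\}$ of
$L^2(\mu)$. We define $H$ as the selfadjoint operator which is diagonal in
this basis. Its spectrum is $2+2\Sigma$. Each $\Psi$ is $e^{-R^2/2}$ times
a polynomial in $x$, $y$ and $s^2$, and is therefore of class $C^2$.

Let $\Pi_\ell(\omega,\omega')$ be the kernel of the projection onto the
spherical harmonics of degree $\ell$. By the Hille--Hardy formula
\cite[Theorem 5.1]{Sz}, the kernel of $e^{-wH_x}$ with respect to
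$|x|^{2\alpha}dx$ is
\[
\frac{c\,(ss')^{-\nu_0}}{\sinh2w}\,e^{-\frac12(s^2+s'^2)\coth2w}
\sum_\ell I_{\nu_\ell}\Big(\frac{ss'}{\sinh2w}\Big)\Pi_\ell(\omega,\omega').
\]
The series converges locally uniformly, so we may let $w\to it$ with
$0<|t|\le1$. The kernel $K_t$ of $e^{-itH_x}$ then satisfies
\begin{equation}\label{kernel}
|K_t(x,x')|=c\,|\sin2t|^{-1-\nu_0}\rho^{-\nu_0}|G(\rho)|,\qquad
\rho=\frac{ss'}{|\sin2t|},
\end{equation}
where
\[
G(\rho)=\sum_\ell e^{i\pi\nu_\ell/2}J_{\nu_\ell}(\rho)\Pi_\ell(\omega,\omega').
\]
Sums of this type govern the dispersive estimates on cones; see
\cite{Fo,JZ,Ta}. In our case $\nu_\ell$ is linear in $\ell$ and a
logarithmic loss does no harm, so there is a short proof of the bound we
need.

\begin{lemma}\label{bessel}
Uniformly in $\omega$ and $\omega'$,
\[
|G(\rho)|\lesssim\rho^{\nu_0}\quad(\rho\le1),\qquad
|G(\rho)|\lesssim\rho^{\frac{m-2}2}\ln(2\rho)\quad(\rho\ge1).
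\]
\end{lemma}

\begin{proof}
The first bound follows from $|J_\nu(\rho)|\le(\rho/2)^\nu/\Gamma(\nu+1)$
and the polynomial growth of $\Pi_\ell$. For $m=1$ the sum has two terms,
each of size $O(\rho^{-1/2})$. Let $m\ge2$ and $\rho\ge1$. Schl\"afli's
integral \cite[\S6.2]{Wa} can be written as
\[
e^{i\pi\nu/2}J_\nu(\rho)=\frac1{2\pi}
\int_{-\frac\pi2+i\infty}^{\frac{3\pi}2+i\infty}
e^{i\rho\cos\theta+i\nu\theta}\,d\theta,
\]
with a contour in the open upper half plane. Hence
$2\pi G=\int e^{i\rho\cos\theta}S(\theta)\,d\theta$, where $S$ is given by
the Poisson kernel of the ball,
\[
S(\theta)=\sum_\ell e^{i\nu_\ell\theta}\Pi_\ell
=\frac{c\,e^{i\nu_0\theta}(1-\zeta^2)}
{\big((1-\zeta e^{i\varphi})(1-\zeta e^{-i\varphi})\big)^{m/2}},
\qquad\zeta=e^{i\theta/\kappa}.
\]
Here $\varphi\in[0,\pi]$ is the angle between $\omega$ and $\omega'$.

Write $\theta=a+ib$, so that $|e^{i\rho\cos\theta}|=e^{\rho\sin a\sinh b}$.
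We let the contour begin with the polygon through $-\frac\pi2+i\infty$,
$-\frac\pi2+i$, $i$, and end with the polygon through $\pi+i$,
$\frac{3\pi}2+i$, $\frac{3\pi}2+i\infty$. On these parts $S$ is bounded,
and they contribute $O(1)$. In between we descend along $a=0$, follow the
graph
\[
b=(\rho^{\frac12}+\rho a)^{-1},\qquad0\le a\le\pi,
\]
whose slope is at most $1$ in absolute value, and ascend along $a=\pi$. On
this middle part $|e^{i\rho\cos\theta}|\lesssim1$ and
$(a+b)b\gtrsim\rho^{-1}$.

Since $\kappa>1$, the angle $a/\kappa+\varphi$ stays away from $2\pi$.
Therefore
\[
|1-\zeta^2|\lesssim a+b\lesssim|1-\zeta e^{i\varphi}|,\qquad
|1-\zeta e^{-i\varphi}|\gtrsim b+|a-\kappa\varphi|,
\]
and
\[
|S(\theta)|\lesssim\frac{((a+b)b)^{1-\frac m2}}{b+|a-\kappa\varphi|}
\lesssim\frac{\rho^{\frac{m-2}2}}{b+|a-\kappa\varphi|}.
\]
As $b\gtrsim\rho^{-1}$, integration along the three pieces costs a factor
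$\ln(2\rho)$.
\end{proof}

We let $Y=L^p(dz)$. Its dual with respect to the inner product
$\langle\cdot,\cdot\rangle$ of $L^2(\mu)$ is the space $Y^*$ with norm
$\||x|^{2\alpha}f\|_{L^{p'}}$. To prove that a bounded operator on
$L^2(\mu)$ extends to a map $Y^*\to Y$, we may test it on bounded functions
with compact support in $\{x\ne0\}$. Let $\chi_i$ be the characteristic
function of the shell $\{2^i\le s<2^{i+1}\}$.

\begin{proposition}\label{disp}
There is $\gamma>0$ such that for $0<|t|\le1$ and $i,j\in\Z$,
\begin{equation}\label{dispe}
\|\chi_ie^{-itH}\chi_j\|_{Y^*\to Y}\lesssim\frac1{|t|}
\min\Big\{\frac{2^{i+j}}{|t|},\frac{|t|}{2^{i+j}}\Big\}^\gamma .
\end{equation}
\end{proposition}

\begin{proof}
Put $\rho=2^{i+j}/|t|$ and $A=\chi_ie^{-itH}|x|^{-2\alpha}\chi_j$. We need
the $L^{p'}\to L^p$ norm of $A$. The kernel of $e^{-itH_y}$ is
$O(|t|^{-k/2})$. If $\rho\ge1$, then \eqref{kernel}, Lemma \ref{bessel}
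and unitarity in $L^2(\mu)$ give
\[
\|A\|_{L^1\to L^\infty}\lesssim
|t|^{-\frac d2}\rho^{\frac{(m-2)\alpha}{2\kappa}}\ln(2\rho),\qquad
\|A\|_{L^2\to L^2}\lesssim(|t|\rho)^{-\frac\alpha\kappa}.
\]
If $\rho\le1$, we obtain the $L^2$ bound from the Hilbert--Schmidt norm in
$x$ and unitarity in $y$. The $i$-th shell has measure
$c\,2^{im/\kappa}$ in $\R^m$, so
\[
\|A\|_{L^1\to L^\infty}\lesssim|t|^{-\frac d2},\qquad
\|A\|_{L^2\to L^2}\lesssim|t|^{-1-\nu_0}(|t|\rho)^{\frac m{2\kappa}}
=|t|^{-\frac\alpha\kappa}\rho^{\frac m{2\kappa}}.
\]
We interpolate, giving the $L^1\to L^\infty$ bound the weight $2/Q$. The
power of $|t|^{-1}$ is
\[
\frac dQ+\frac{(Q-2)\alpha}{Q\kappa}=1 .
\]
The power of $\rho$ is $-\alpha k/Q$ in the first case, apart from the
logarithm, and $m/(\kappa p)$ in the second.
\end{proof}

\section{Resolvent bounds}

Integrating \eqref{dispe} in $t$ gives a bound which is uniform in $i$ and
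$j$ but has no decay in $|i-j|$. We recover the decay by a stationary
version of the bilinear argument of Keel and Tao \cite{KeT}.

\begin{lemma}\label{short}
Let $\varphi\in C^2(0,\infty)$ vanish for $t\ge1$ and satisfy
$|\varphi^{(a)}(t)|\lesssim t^{-a}$ for $a=0,1,2$. Then, uniformly in
$\lambda\in\R$,
\[
\Big\|\int_0^\infty\varphi(t)e^{\mp it(H-\lambda)}dt\Big\|_{Y^*\to Y}
\lesssim1 .
\]
\end{lemma}

\begin{proof}
A smooth partition of unity splits the operator into pieces $M_l(H)$,
$l\le0$, in which $t\approx2^l$. By \eqref{dispe},
\begin{equation}\label{first}
\|\chi_iM_l(H)\chi_j\|_{Y^*\to Y}\lesssim2^{-\gamma|l-i-j|}.
\end{equation}
The Fourier transform of $(1-|t|)_+^2$ is $4(\xi-\sin\xi)/\xi^3$, which is
comparable to $(1+|\xi|)^{-2}$. Two integrations by parts therefore give
\[
|M_l(\xi)|\lesssim\frac{2^l}{(1+2^l|\xi-\lambda|)^2}\approx
F_l(\xi):=\int(1-2^{-l}|t|)_+^2\,e^{-it(\xi-\lambda)}dt .
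\]
Again by \eqref{dispe},
$\|\chi_iF_l(H)\chi_i\|_{Y^*\to Y}\lesssim2^{-\gamma(2i-l)_+}$. The
Cauchy--Schwarz inequality
\[
|\langle M_l(H)f_1,f_2\rangle|^2\lesssim
\langle F_l(H)f_1,f_1\rangle\langle F_l(H)f_2,f_2\rangle
\]
and the identity $2\max\{i,j\}=|i-j|+i+j$ now yield
\begin{equation}\label{second}
\|\chi_iM_l(H)\chi_j\|_{Y^*\to Y}\lesssim
2^{-\frac\gamma2(|i-j|-|l-i-j|)}.
\end{equation}
The geometric mean of \eqref{first} and \eqref{second} is
$2^{-\frac\gamma4(|i-j|+|l-i-j|)}$. We sum first over $l$. The sum over $i$
and $j$ is then bounded by Schur's test, since
$\sum_j\|\chi_jf\|_{Y^*}^2\le\|f\|_{Y^*}^2$.
\end{proof}

\begin{proposition}\label{res}
Let $\tau\notin\Sigma$ and $\mathcal R(\sigma)=(H-2\tau-2+i\sigma)^{-1}$,
$\sigma\in\R$. Then $\mathcal R(\sigma)$ maps $Y^*$ into $Y\cap L^2(\mu)$,
and
\begin{equation}\label{rese}
\|\partial_\sigma^a\mathcal R(\sigma)\|_{Y^*\to Y}\lesssim
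\eta(\tau)^{-1}|\sigma|^{-a},\qquad a=0,1,2 .
\end{equation}
\end{proposition}

\begin{proof}
Choose an even $\varphi\in C_0^\infty(-1,1)$ whose Fourier transform is
nonnegative everywhere and positive on $[-1,1]$. Lemma \ref{short}, used
with both signs, shows that the spectral projectors $1_{[N,N+1)}(H)$ are
uniformly bounded from $Y^*$ to $L^2(\mu)$. Consequently
\begin{equation}\label{mult}
\|F(H)\|_{Y^*\to Y}\lesssim\sum_{N\in\Z}
\sup\{|F(\xi)|:\xi\in(2+2\Sigma)\cap[N,N+1)\}.
\end{equation}

Let $\zeta=2\tau+2-i\sigma$. On the spectrum
$|\xi-\zeta|\gtrsim\eta(\tau)+|\sigma|$. For $F=(\xi-\zeta)^{-1-a}$ and
$a\ge1$ the sum in \eqref{mult} is at most a multiple of
$(\eta(\tau)+|\sigma|)^{-1-a}+(1+|\sigma|)^{-a}$. This proves \eqref{rese}
for $a=1,2$. The choice $F=|\xi-\zeta|^{-2}$ gives the mapping property
into $L^2(\mu)$.

For $a=0$ we may assume that $\im\zeta\ge0$, by passing to adjoints. Let
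$\beta\in C_0^\infty(-1,1)$ equal $1$ near $0$. Integration by parts gives
\[
\frac1{\xi-\zeta}=i\int_0^\infty\beta(t)e^{-it(\xi-\zeta)}dt
-\frac1{\xi-\zeta}\int_0^\infty\beta'(t)e^{-it(\xi-\zeta)}dt .
\]
The first term is covered by Lemma \ref{short} with
$\varphi=\beta e^{-t\im\zeta}$. The second is bounded by a multiple of
$|\xi-\zeta|^{-1}(1+|\xi-\zeta|)^{-1}$ and is covered by \eqref{mult}.
\end{proof}

\section{$L^p$ estimates with polynomial weights}

In this section we prove Theorem \ref{carleman}. The intermediate step is
a parabolic Carleman estimate, of the type obtained for the heat operator
in \cite{EV}. We state it only for functions which do not depend on time.
The time variable is a multiple of $r^2$.

\begin{proposition}\label{gauss}
For $u$ and $\tau$ as in Theorem \ref{carleman},
\[
\int_0^\infty\|r^{-\tau}e^{-\frac{R^2}{2r^2}}u\|_{L^p}^2\frac{dr}r
\lesssim\frac1{\eta(\tau)^2}
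\int_0^\infty\|r^{-\tau}e^{-\frac{R^2}{2r^2}}Pu\|_{L^{p'}}^2\frac{dr}r .
\]
\end{proposition}

\begin{proof}
Let $r=e^{-2t}$, $\beta=\tau-\frac{d-2}2$ and
\[
v(t)=r^{-\beta}e^{-R^2/2}\,u\circ D_r,\qquad
f(t)=-r^{-\beta}e^{-R^2/2}L(u\circ D_r).
\]
By scaling, the two norms in the proposition are $\|v(t)\|_Y$ and
$\|f(t)\|_{Y^*}$. They decay exponentially as $|t|\to\infty$, because
$\tau>0$ and $u$ vanishes near the origin. By H\"older's inequality the
same is true of $\|v(t)\|_{L^2(\mu)}$.

Let $H\Psi=\lambda\Psi$, with $\Psi$ in our basis. The $C^2$ function
$\Theta=e^{-R^2/2}\bar\Psi$ solves
$L\Theta+2Z\Theta=-(\lambda+d)\Theta$. We differentiate the identity
\[
\langle v(t),\Psi\rangle=r^{-\beta-d}\int u\;\Theta\circ D_{1/r}\,d\mu
\]
and integrate by parts. Since $d+2\beta=2\tau+2$, the result is
\[
(\partial_t+\lambda-2\tau-2)\langle v,\Psi\rangle=\langle f,\Psi\rangle .
\]
After a Fourier transform in $t$ this says that the two functions
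$\hat v(\sigma)$ and $\mathcal R(\sigma)\hat f(\sigma)$, both in
$L^2(\mu)$, have the same coefficients. Hence they are equal.

We conclude with the dyadic decomposition in time frequency used in
\cite{EV} and \cite[\S5]{KT2}. Let $S_j$, $j\in\Z$, be smooth
Littlewood--Paley projections in $t$, and let $\tilde S_j$ be enlarged
ones with $S_j\tilde S_j=S_j$. By \eqref{rese}, $S_jv$ is the convolution
of $\tilde S_jf$ with a kernel whose $Y^*\to Y$ norm is at most a multiple
of $\eta(\tau)^{-1}2^j(1+2^j|t|)^{-2}$. The square function in $t$
defines an equivalent norm on $L^2_tL^q$ for $1<q<\infty$; see \cite{RRT}.
As $p'\le2\le p$, Minkowski's inequality gives
\[
\|v\|_{L^2Y}^2\lesssim\sum_j\|S_jv\|_{L^2Y}^2
\lesssim\eta(\tau)^{-2}\sum_j\|\tilde S_jf\|_{L^2Y^*}^2
\lesssim\eta(\tau)^{-2}\|f\|_{L^2Y^*}^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{carleman}]
In Proposition \ref{gauss} we interchange the norms in $r$ and in $z$.
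Since $p'\le2\le p$, this decreases the left side and increases the right
side. It remains to observe that
\[
\int_0^\infty r^{-2\tau}e^{-R^2/r^2}\frac{dr}r
=\tfrac12\Gamma(\tau)R^{-2\tau}.\qedhere
\]
\end{proof}

\section{Convexity transversal to the degenerate set}\label{sweight}

The rest of the paper is devoted to Theorem \ref{t4}. A weight depending
only on $R$ does not localize to the regions, of size $s$, in which $P$ is
uniformly elliptic. Following \cite[\S6]{KT2} we add a second convex term,
and we pay for its errors with the convexity of the first. Let
\begin{equation}\label{theta}
\vartheta=1-\frac nQ>0,\qquad\delta=\frac\vartheta{10},\qquad
F(t)=2t+1-(1+t)^{1-\delta}.
\end{equation}
Then $F(0)=0$, $1\le F'\le2$ and $F''\approx(1+t)^{-1-\delta}$ for
$t\ge0$. Given $0<\e<1$ and $\tau\ge1$ we define
\begin{equation}\label{Phi}
T=\tau R^{-1-\e},\qquad\Lambda=Ts,\qquad\Phi=\tau R^{-\e}+c_1F(\Lambda).
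\end{equation}
Here $T$ is the local frequency, and $\Lambda$ is the distance to
$\{x=0\}$ in wavelengths. For $0<c_1\le\frac12$ we have
\begin{equation}\label{size}
\tau R^{-\e}\le\Phi\le2\tau R^{-\e}.
\end{equation}
In the next lemma, gradients, lengths and Hessians are those of $g$.

\begin{lemma}\label{pseudo}
If $c_1$ is small enough, depending on $\e$, then in the region
$\Lambda\ge1$ we have $|\nabla\Phi|\approx T$ and
\begin{equation}\label{pc}
\Hess\Phi(\nu,\nu)+\Hess\Phi(\xi,\xi)\gtrsim\Lambda^{1-\delta}s^{-2}
\end{equation}
for $\nu=\nabla\Phi/|\nabla\Phi|$ and all unit vectors $\xi\perp\nu$.
\end{lemma}

\begin{proof}
From \eqref{metric} we read off that $|dR|=|ds|=1$, $g(dR,ds)=s/R$,
$\Hess R=R^{-1}(g-dR^2)$ and $\Hess s\ge0$. Hence
\[
d\Phi=-\e T\,dR+c_1F'(\Lambda)\,d\Lambda,\qquad
d\Lambda=T\Big(ds-(1+\e)\frac sR\,dR\Big),
\]
and $\Hess\Lambda\ge-CTR^{-1}g$ with an absolute constant $C$. It follows
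that
\[
\Hess\Phi\ge\frac{\e T}R\big((2+\e)dR^2-g\big)-\frac{2Cc_1T}R\,g
+c_1F''(\Lambda)\,d\Lambda^2 .
\]
Take $c_1\ll\e^2$. Then $|\nabla\Phi|\approx T$, and $\nu$ is so close to
$-\nabla R$ that $(2+\e)dR(\nu)^2-2\ge\e/2$. The left side of \eqref{pc}
is therefore at least
\[
\frac{\e^2T}{4R}+c_1F''(\Lambda)\,d\Lambda(\nu)^2 .
\]
Now $g(d\Lambda,d\Phi)=T^2(c_1F'+O(s/R))$. If $s/R$ is below a small
multiple of $c_1$, then $d\Lambda(\nu)\gtrsim T$, and the second term is
$\gtrsim\Lambda^{-1-\delta}T^2=\Lambda^{1-\delta}s^{-2}$. Otherwise
$s\approx R$, and the first term is comparable to $\Lambda s^{-2}$.
\end{proof}

\section{$L^p$ Carleman estimates in the elliptic region}\label{sell}

Let $U$ be the Euclidean unit ball in $\R^n$ and let $\lambda$ be a large
parameter. On $2U$ we consider an operator
$\mathcal A=\partial_ja^{jl}\partial_l$ and a real weight $\phi$, and we
put
\[
q(z,\xi)=(1+|\xi|^2)^{-1}a^{jl}(\xi_j+i\partial_j\phi)(\xi_l+i\partial_l\phi).
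\]
Both $\mathcal A$ and $\phi$ may depend on $\lambda$. We assume the
following, with constants which do not:
\begin{itemize}
\item[(H1)] The matrix $(a^{jl})$ is real, symmetric and uniformly
positive. It is bounded together with all its derivatives, so is
$\nabla\phi$, and $|\nabla\phi|\gtrsim1$.
\item[(H2)] On the set $\{q=0\}$ we have
$\{\re q,\im q\}\gtrsim\lambda^{-\delta}$.
\end{itemize}
The Poisson bracket is $\{a,b\}=a_\xi\cdot b_z-a_z\cdot b_\xi$. For fixed
$z$ and bounded $\xi$, $|q|$ controls the distance from $\xi$ to the zero
set of $q$. For large $\xi$ we have $|q|\gtrsim1$. Thus (H2) is equivalent
to
\begin{equation}\label{H2}
\{\re q,\im q\}+C|q|\gtrsim\lambda^{-\delta}\quad\text{on }2U\times\R^n .
\end{equation}
In particular (H2) survives perturbations of $\phi$ which are
$o(\lambda^{-\delta})$ in $C^2$.

We write $\mathcal A_\phi=e^{\lambda\phi}\mathcal Ae^{-\lambda\phi}$ and
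$\|w\|_{\pm1}=\|(\lambda^2-\Delta)^{\pm\frac12}w\|_{L^2}$. The first step
is H\"ormander's $L^2$ estimate, in which we keep track of the small
convexity.

\begin{lemma}\label{l2}
For large $\lambda$ and $w\in H^1$ supported in $U$,
\[
\|w\|_1\lesssim\lambda^{\frac{1+\delta}2}\|\mathcal A_\phi w\|_{-1}.
\]
\end{lemma}

\begin{proof}
Let $\psi_0\in C_0^\infty(\frac32U)$ equal $1$ on $U$, and let
$\psi_1\in C_0^\infty(2U)$ equal $1$ on $\frac32U$. With
$J=(1-\lambda^{-2}\Delta)^{1/2}$ we write
\[
-\lambda^{-2}J^{-1}\psi_1\mathcal A_\phi J^{-1}=A+iB,
\]
where $A$ and $B$ are selfadjoint. They are semiclassical operators of
order zero with parameter $\lambda^{-1}$, and their principal symbols
satisfy $a+ib=\psi_1q$. By \eqref{H2}, for large constants $C_1$ and $C_2$,
\[
\{a,b\}+C_1\lambda^\delta(a^2+b^2)+C_2(1-\psi_0)^2\gtrsim\lambda^{-\delta}
\quad\text{on }\R^{2n}.
\]
We apply the sharp G{\aa}rding inequality \cite[Theorem 4.32]{Zw} to
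$v=Jw$. The errors are $O(\lambda^{\delta-1})\|v\|_{L^2}^2$. The function
$(1-\psi_0)v=[J,\psi_0]w$ has norm $O(\lambda^{-1})\|v\|_{L^2}$. Since
$\delta<\frac12$ both contributions can be absorbed, and
\[
\begin{split}
\lambda^{-\delta}\|v\|_{L^2}^2&\lesssim\lambda(i[A,B]v,v)
+C_1\lambda^\delta(\|Av\|_{L^2}^2+\|Bv\|_{L^2}^2)\\
&\le\lambda\|(A+iB)v\|_{L^2}^2 .
\end{split}
\]
This is the assertion.
\end{proof}

As in \cite{KT1} and \cite[\S7]{KT2}, this bound controls the errors
created by freezing the coefficients on cubes of side $\lambda^{-1/2}$.

\begin{proposition}\label{lp}
Let $\lambda$ be large, and let $v\in H^1$ be supported in $\frac34U$ with
$\mathcal Av\in L^{p'}$. Then for every measurable set $E$,
\begin{align}
\|e^{\lambda\phi}v\|_{L^p}&\lesssim
\lambda^{\frac\delta2-\frac{3\vartheta}2}
\|e^{\lambda\phi}\mathcal Av\|_{L^{p'}},\label{lp1}\\
\|e^{\lambda\phi}\nabla v\|_{L^2(E)}&\lesssim\lambda^{\frac\delta2}
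\big(\lambda^{-\frac{3\vartheta}4}
+\lambda^{1-\frac{3\vartheta}2}|E|^{\frac1Q}\big)
\|e^{\lambda\phi}\mathcal Av\|_{L^{p'}}.\label{lp2}
\end{align}
\end{proposition}

\begin{proof}
Set $w=e^{\lambda\phi}v$ and $f=\mathcal A_\phi w$. We cover $\frac34U$ by
disjoint cubes $I_j$ of side $\lambda^{-1/2}$. Let $\psi_j$ be a cutoff on
this scale which equals $1$ on $I_j$ and is supported in $2I_j$. Let
$\mathcal A_j$ be the operator obtained from $\mathcal A_\phi$ by freezing
the matrix $a$ and $\nabla\phi$ at the center of $I_j$. Denoting its symbol
by $q_j$, we define
\[
\omega_j=|q_j|+\lambda^{\frac32},\qquad
\|h\|_{Y_j}=\|\omega_j^{1/2}\hat h\|_{L^2}.
\]
The multiplier $\tilde{\mathcal A}_j$ with symbol $\omega_jq_j/|q_j|$ is an
isometry of $Y_j$ onto its dual $Y_j'$. It differs from $\mathcal A_j$ by
an operator of $L^2$ norm $\lambda^{3/2}$.

\smallskip
{\bf Step 1: Embeddings.} We claim that
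\begin{equation}\label{emb}
\|h\|_1\lesssim\lambda^{\frac14}\|h\|_{Y_j},\qquad
\|h\|_{L^p}\lesssim\lambda^{-\frac{3\vartheta}4}\|h\|_{Y_j}.
\end{equation}
The first bound holds because
$\lambda^2+|\xi|^2\lesssim\lambda^{1/2}\omega_j$. For the second, a linear
change of variables reduces $-q_j$ to
$|\xi|^2-\lambda_j^2+2i\lambda_j\xi_1$, with $\lambda_j\approx\lambda$. If
$n\ge3$ we use the inequality
\[
\|h\|_{L^{\frac{2n}{n-2}}}\lesssim\|(|q_j|+\lambda_j)^{\frac12}\hat h\|_{L^2}.
\]
It is a consequence of the Stein--Tomas theorem which goes back to
\cite{KRS}; up to a modulation it is \cite[Lemma 3.3]{Ha}. Interpolation
with $\|h\|_{L^2}\le\lambda^{-3/4}\|h\|_{Y_j}$ gives \eqref{emb}. If $n=2$,
then $|q_j|=|\xi-\lambda_je_2|\,|\xi+\lambda_je_2|$ is at least the square
of the distance to the nearer zero. Hence
$\|\omega_j^{-1/2}\|_{L^Q}\lesssim\lambda^{-3\vartheta/4}$, and we use the
Hausdorff--Young inequality.

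\smallskip
{\bf Step 2: The parametrix.} Write
$\|h\|_{1,j}=\|\nabla h\|_{L^2(2I_j)}+\lambda\|h\|_{L^2(2I_j)}$. On $2I_j$
the functions $a$ and $\nabla\phi$ vary by $O(\lambda^{-1/2})$, and
$|\nabla\psi_j|\lesssim\lambda^{1/2}$. Therefore
\begin{align}
|(\mathcal A_\phi\psi_jh-\psi_j\tilde{\mathcal A}_jh,h')|
&\lesssim\lambda^{-\frac12}\|h\|_1\|h'\|_{1,j},\label{c1}\\
|(\tilde{\mathcal A}_j\psi_jh-\psi_j\mathcal A_\phi h,h')|
&\lesssim\lambda^{-\frac12}\|h\|_{1,j}\|h'\|_1 .\label{c2}
\end{align}
Let $w_j=\tilde{\mathcal A}_j^{-1}(1_{I_j}f)$, $w^0=\sum\psi_jw_j$ and
$M=\lambda^{-3\vartheta/4}\|f\|_{L^{p'}}$. The dual of \eqref{emb} and
$p'\le2$ give $\sum\|w_j\|_{Y_j}^2\lesssim M^2$. Since the cubes $2I_j$
have bounded overlap, \eqref{emb} and \eqref{c1} imply
\[
\|w^0\|_1\lesssim\lambda^{\frac14}M,\qquad
\|\mathcal A_\phi w^0-f\|_{-1}\lesssim\lambda^{-\frac14}M .
\]
Lemma \ref{l2}, applied to $w-w^0$, shows that
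$\|w\|_1\lesssim\lambda^{\frac14+\frac\delta2}M$.

\smallskip
{\bf Step 3: Return to the cubes.} By \eqref{c2} and the duals of
\eqref{emb},
\[
\|\psi_jw\|_{Y_j}=\|\tilde{\mathcal A}_j\psi_jw\|_{Y_j'}\lesssim
\lambda^{-\frac{3\vartheta}4}\|\psi_jf\|_{L^{p'}}
+\lambda^{-\frac14}\|w\|_{1,j}.
\]
Thus $\sum\|\psi_jw\|_{Y_j}^2\lesssim\lambda^\delta M^2$, and \eqref{lp1}
follows from \eqref{emb}.

For \eqref{lp2} we split $\psi_jw$ at the frequency $K\lambda$, with $K$ a
large constant. On the high frequency part the $Y_j$ norm dominates
$\|\cdot\|_1$. On the low frequency part a derivative costs $K\lambda$ in
$Y_j$, and we use \eqref{emb} and H\"older's inequality on $E$. This gives
\[
\big\||\nabla w|+\lambda|w|\big\|_{L^2(E\cap I_j)}\lesssim
\big(1+\lambda^{1-\frac{3\vartheta}4}|E|^{\frac1Q}\big)\|\psi_jw\|_{Y_j}.
\]
Summing the squares we obtain \eqref{lp2}.
\end{proof}

\section{The gradient term and the proof of Theorem \ref{t4}}

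We prove Theorem \ref{t4} by showing that, for large $\tau$, the local
size of $e^\Phi u$ cannot have an interior maximum. One argument is needed
where $\Lambda$ is large and another where it is bounded.

\subsection{The elliptic region}
The factor in \eqref{lp2} is small only if $E$ is small. The next lemma
allows us to concentrate the gradient term on a suitable set by tilting
the weight.

\begin{lemma}[Wolff \cite{Wo}]\label{wolff}
Let $\mathfrak m$ be a finite, nonzero, positive measure with compact
support in $\R^n$, and let $K$ be a convex body. Then there are points
$b_j\in K$ and disjoint convex sets $E_j$ such that $E_j$ carries at least
half of the mass of $e^{b_j\cdot z}\mathfrak m$, and
$\sum_j|E_j|^{-1}\ge c_n|K|$.
\end{lemma}

\begin{proposition}\label{interior}
Assume {\rm(H1)} and {\rm(H2)}. Let $u\in H^1(U)$ solve
$\mathcal Au=Vu+W\cdot\nabla u$, with
$\|V\|_{L^{Q/2}(U)}+\|W\|_{L^Q(U)}\lesssim1$. Then for large $\lambda$,
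\[
\|e^{\lambda\phi}u\|_{L^p(\frac14U)}\le e^{-\sqrt\lambda}\,
\|e^{\lambda\phi}u\|_{L^p(U)} .
\]
\end{proposition}

\begin{proof}
Let $v=\psi u$, where $\psi\in C_0^\infty(\frac34U)$ equals $1$ on
$\frac12U$. Then $\mathcal Av=Vv+W\cdot\nabla v+f$, with $f$ supported in
$\{|z|\ge\frac12\}$. The energy inequality \eqref{en1} holds equally for
$\mathcal A$. Using it with a cutoff multiplied by $e^{\lambda\phi}$, we get
\begin{equation}\label{fbound}
\|e^{\lambda\phi}f\|_{L^{p'}}\lesssim\lambda\|e^{\lambda\phi}u\|_{L^p(U)}.
\end{equation}
The weights
\[
\phi_b=\phi+\lambda^{-2\delta}(b\cdot z-|z|^2),\qquad|b|\le\tfrac18,
\]
satisfy (H1) and (H2) uniformly. We claim that for some such $b$,
\begin{equation}\label{wsmall}
\|e^{\lambda\phi_b}W\cdot\nabla v\|_{L^{p'}}\lesssim
\lambda^{-\frac\vartheta4}\|e^{\lambda\phi_b}\mathcal Av\|_{L^{p'}} .
\end{equation}

We may suppose that $W\cdot\nabla v\not\equiv0$, and we extend $W$ by zero.
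Apply Lemma \ref{wolff} to the measure
$|e^{\lambda\phi_0}W\cdot\nabla v|^{p'}dz$ and the ball of radius
$p'\lambda^{1-2\delta}/8$ about the origin. Then
\[
\sum_j|E_j|^{-1}\gtrsim\lambda^{(1-2\delta)n},\qquad
\sum_j\|W\|_{L^Q(E_j)}^Q\lesssim1 .
\]
Hence one of these sets, call it $E$, satisfies
\[
|E|^{\frac1Q}\|W\|_{L^Q(E)}\lesssim\lambda^{-(1-2\delta)\frac nQ}
\le\lambda^{\vartheta-1+2\delta}.
\]
For the corresponding $b$, the left side of \eqref{wsmall} is at most
$2\|W\|_{L^Q(E)}\|e^{\lambda\phi_b}\nabla v\|_{L^2(E)}$. Now \eqref{lp2}
gives \eqref{wsmall}, since
$\frac{5\delta}2-\frac\vartheta2=-\frac\vartheta4$.

By \eqref{lp1} the term $Vv$ obeys the same bound. Both terms can be
absorbed, which leaves
$\|e^{\lambda\phi_b}v\|_{L^p}\lesssim\|e^{\lambda\phi_b}f\|_{L^{p'}}$. The
function $b\cdot z-|z|^2$ is at least $-\frac3{32}$ on $\frac14U$ and at
most $-\frac3{16}$ on the support of $f$. Since $1-2\delta>\frac12$, the
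proposition follows from \eqref{fbound}.
\end{proof}

\subsection{The degenerate layer}
Here we use the fact that no wave is guided along $\{x=0\}$.

\begin{lemma}\label{liouville}
Let $Pv=0$ in $\R^n$. Suppose that for some $b\in\R^k$ and $c>0$,
\[
\sup_{y_0}\int_{|y-y_0|<1}\int_{\R^m}e^{b\cdot y+cs}|v|\,dx\,dy<\infty .
\]
Then $v=0$.
\end{lemma}

\begin{proof}
By \eqref{radial}, the $C^2$ function
\[
e_\zeta(x)=h_\ell(x)\sum_{i\ge0}
\frac{(\zeta s^2/4)^i}{i!\,\Gamma(i+\nu_\ell+1)}
\]
solves $\Delta_xe_\zeta=\zeta|x|^{2\alpha}e_\zeta$. For $\zeta$ in a small
complex disc about $0$, both $e_\zeta$ and its gradient are
$O(e^{cs/2})$. We test the equation with $e_\zeta(x)\varphi(y)$,
$\varphi\in C_0^\infty$, inserting and then removing a cutoff in $x$. This
shows that
\[
M_\zeta(y)=\int v\,e_\zeta|x|^{2\alpha}dx
\qquad\text{satisfies}\qquad(\Delta_y+\zeta)M_\zeta=0 .
\]
The function $e^{b\cdot y}M_\zeta$ is a tempered distribution which depends
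holomorphically on $\zeta$. Its Fourier transform $N_\zeta$ is supported
in $\{\xi:(\xi+ib)\cdot(\xi+ib)=\zeta\}$. If a test function $\varphi$ has
sufficiently small support, then $N_\zeta(\varphi)$ vanishes on a nonempty
open subset of the disc, and hence on all of it. Thus $M_\zeta=0$ for all
$\zeta$ in the disc.

It follows that for almost every $y$, the image of
$v\,h_\ell|x|^{2\alpha}dx$ under $x\mapsto s$ is an exponentially decaying
measure on $[0,\infty)$ whose even moments vanish. Its cosine transform is
analytic in a strip and has zero Taylor series, so the measure is zero.
Letting $h_\ell$ run through a basis we conclude that $v=0$.
\end{proof}

\subsection{Proof of Theorem \ref{t4}}
Fix $0<\e<\min\{\e_0,1\}$, and let $\Phi$ be as in Lemma \ref{pseudo}. By
homogeneity there is $c_0>0$ with the following two properties. If
$\varrho\le2c_0R(z)$, then $R/R(z)\in[\frac12,2]$ on $z+D_\varrho(2U)$. If
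$\varrho\le2c_0s(z)$, then also $s/s(z)\in[\frac12,2]$ there. For
$0<R(z)<\frac14$ we set
\[
\varrho(z)=c_0\big(s(z)+T(z)^{-1}\big)\le2c_0R(z),\qquad
\Omega(z)=z+D_{\varrho(z)}(\tfrac14U),
\]
and we define
\[
\mathcal M_\tau=\sup_{0<R(z)<1/4}\|e^\Phi u\|_{L^p(\Omega(z))} .
\]
By \eqref{size},
\begin{equation}\label{upper}
\|e^\Phi u\|_{L^p(\Omega(z))}\le
e^{4\tau R(z)^{-\e}}\|u\|_{L^p(B_{2R(z)})}.
\end{equation}
In view of \eqref{en2} and $\e<\e_0$, the number $\mathcal M_\tau$ is
finite.

Suppose that $u$ vanishes in no neighborhood of the origin. Then its
support contains points $z$ with $x\ne0$ and $R(z)$ arbitrarily small. For
such $z$ the set $\Omega(z)$ contains a neighborhood of $z$ which does not
depend on $\tau$. Hence $\tau^{-1}\ln\mathcal M_\tau\to\infty$ as
$\tau\to\infty$. We choose $z_\tau=(x_\tau,y_\tau)$ with
\begin{equation}\label{max}
\|e^\Phi u\|_{L^p(\Omega(z_\tau))}\ge\tfrac12\mathcal M_\tau .
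\end{equation}
By \eqref{upper}, $z_\tau\to0$. Along a sequence $\tau\to\infty$ one of two
cases occurs.

\smallskip
{\bf Case 1: $\lambda:=\Lambda(z_\tau)\to\infty$.} Then
$\varrho:=\varrho(z_\tau)$ lies between $c_0s(z_\tau)$ and
$2c_0s(z_\tau)$. We pull back by the map $z\mapsto z_\tau+D_\varrho z$.
The operator $\varrho^{2/\kappa}P$ becomes
\[
\mathcal A=\Delta_x+|x+\varrho^{-1/\kappa}x_\tau|^{2\alpha}\Delta_y,
\]
whose coefficient is comparable to $1$ on $2U$. By scale invariance the
new potentials are bounded in $L^{Q/2}$ and $L^Q$.

Let $\phi$ be the pullback of $\Phi/\lambda$. In the new coordinates the
derivatives of positive order of $s/\varrho$ and $R/\varrho$ are bounded,
while $R\ge s\approx\varrho$ and $T\varrho\approx\lambda$. Together with
$|\nabla\Phi|\approx T$ this gives (H1).

The metric $\tilde g=\varrho^{-2}g$ is uniformly smooth in these
coordinates, and $q$ is a positive multiple of the symbol
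$\tilde g^{-1}(\xi+id\phi,\xi+id\phi)$. The latter vanishes exactly when
$\xi\perp d\phi$ and $|\xi|=|d\phi|$. The bracket of its real and imaginary
parts is
\[
4\Hess\phi(\xi,\xi)+4\Hess\phi(\nabla\phi,\nabla\phi),
\]
where vectors and covectors are identified by $\tilde g$. On the zero set,
the positive factor only multiplies the bracket by its square. Thus (H2)
is a restatement of \eqref{pc}.

The set $z_\tau+D_\varrho U$ is covered by a bounded number of sets
$\Omega(z)$. Proposition \ref{interior} therefore gives
$\mathcal M_\tau\lesssim e^{-\sqrt\lambda}\mathcal M_\tau$, which is
impossible.

\small\normalsize
\smallskip
{\bf Case 2: $\Lambda(z_\tau)$ is bounded.} Let $T_\tau=T(z_\tau)$. Since
$T_\tau R(z_\tau)\ge\tau$, we have $|y_\tau|/R(z_\tau)\to1$. We may assume
that $y_\tau/|y_\tau|\to e$. Put
$\iota_\tau(z)=(0,y_\tau)+D_{1/T_\tau}z$. Locally uniformly in $\R^n$,
\[
T_\tau(R\circ\iota_\tau-|y_\tau|)\to e\cdot y,\qquad
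T\circ\iota_\tau/T_\tau\to1,
\]
and consequently
\[
\Phi\circ\iota_\tau-\Phi(0,y_\tau)\to\Phi_\infty=-\e\,e\cdot y+c_1F(s).
\]
Consider the functions
\[
u_\tau=\mathcal M_\tau^{-1}T_\tau^{-\frac Q{\kappa p}}
e^{\Phi(0,y_\tau)}\,u\circ\iota_\tau .
\]
With $U_0=D_{c_0/2}(\frac14U)$, the definition of $\mathcal M_\tau$ implies
\begin{equation}\label{limsup}
\limsup_{\tau\to\infty}\|e^{\Phi_\infty}u_\tau\|_{L^p(z+U_0)}\le1
\qquad\text{for all }z\in\R^n .
\end{equation}
On the other hand, by \eqref{max} there is a fixed compact set $K$ with
$\|u_\tau\|_{L^p(K)}\gtrsim1$.

Each $u_\tau$ solves an equation of the form \eqref{eq}. Its potentials
tend to zero in $L^{Q/2}_{loc}$ and $L^Q_{loc}$, because $\iota_\tau$ maps
compact sets to sets whose measure tends to zero. By \eqref{en1} and
\eqref{limsup}, the $u_\tau$ are locally bounded in $H^1_X$. Rellich's
theorem away from $x=0$, together with the local $L^p$ bound, yields a
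subsequence which converges in $L^2_{loc}$.

The limit $v$ solves $Pv=0$ and inherits the bound \eqref{limsup}. Since
$F(s)\ge s$, Lemma \ref{liouville} applies with $b=-\e e$ and $c=c_1/2$,
so $v=0$. Then \eqref{en2} shows that $u_\tau\to0$ in $L^p(K)$. This
contradiction proves Theorem \ref{t4}.\qed

\appendix
\section{Examples}

\subsection{The exponents}
The function $u=\exp(-R^{-\e})$ vanishes of infinite order at the origin.
For functions of $R$ we have
$Pu=|x|^{2\alpha}(u''+\frac{d-1}Ru')$. Hence in $B_1$,
\[
|Pu|\lesssim R^{-\frac2\kappa-2\e}u,\qquad
|Pu|\lesssim R^{-\frac1\kappa-\e}|Xu| .
\]
Given $r<Q/2$ and $q<Q$, the two coefficients belong to $L^r(B_1)$ and
$L^q(B_1)$ respectively once $\e$ is small. So neither exponent in Theorems
\ref{t1} and \ref{t2} can be lowered.

\subsection{Irrational $\alpha$}
The following example explains why our proof of Theorem \ref{t1} does not
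extend to all $\alpha$.

\begin{proposition}
Let $m,k\ge2$ and $n\ge6$, and let $\alpha$ be badly approximable. Then for
all large $\tau$, any constant in the inequality
$\|R^{-\tau}u\|_{L^p}\le C_\tau\|R^{-\tau}Pu\|_{L^{p'}}$ satisfies
$C_\tau\gtrsim\tau^{(n-5)/Q}$.
\end{proposition}

\begin{proof}
The number $1/\kappa$ is badly approximable too, so any $N$ consecutive
multiples of it are $O(1/N)$-dense modulo $1$. Hence there are integers
$\ell\approx j\approx\tau$ for which
$\tau'=\frac{d-2}2+\frac\ell\kappa+j$ satisfies
$|\tau-\tau'|\lesssim\tau^{-1}$. Let
\[
h=(x_1+ix_2)^\ell(y_1+iy_2)^j,\qquad u=\psi(\tau^{-1}\ln R)\,h,
\]
with $0\ne\psi\in C_0^\infty(\R)$. Since $Ph=0$ and
$Zh=(\frac\ell\kappa+j)h$,
\[
Pu=|x|^{2\alpha}R^{-2}\big(2\tau'\tau^{-1}\psi'+\tau^{-2}\psi''\big)h .
\]
On the support of $u$ we have $R^{-\tau}\approx R^{-\tau'}$. Polar
coordinates based on $S=\{R=1\}$ give
\[
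\|R^{-\tau}u\|_{L^p}\approx\tau^{\frac1p}\|h\|_{L^p(S)},\qquad
\|R^{-\tau}Pu\|_{L^{p'}}\lesssim\tau^{\frac1{p'}}\|h\|_{L^{p'}(S)}.
\]
On $S$ we write $s=\sin\theta$ and $y=\omega'\cos\theta$. Then $|h|$ is a
constant multiple of
\[
(\sin\theta)^{\ell/\kappa}(\cos\theta)^j
|\omega_1+i\omega_2|^\ell|\omega_1'+i\omega_2'|^j,
\]
and the measure is
$c(\sin\theta)^{\frac m\kappa-1}(\cos\theta)^{k-1}d\theta\,d\omega\,d\omega'$.
The integrals are products of Beta functions, and Stirling's formula gives
$\|h\|_{L^r(S)}\approx\tau^{-\frac{n-3}{2r}}\max_S|h|$. The claim follows
because $\frac1{p'}-\frac1p=\frac2Q$.
\end{proof}

\end{document}
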